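\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calO}{{\mathcal O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
\newcommand{\demph}[1]{{\sl #1}}

\title{Liouville Theorems on Nilpotent Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 A nilpotent covering is a Galois covering with nilpotent deck group.
 We prove that on a nilpotent covering of any compact complex manifold, the holomorphic functions of a given polynomial growth form a
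 finite-dimensional space.
 This was known for K\"ahler manifolds and for abelian coverings.
 The result also holds over Zariski open subsets, and all functions of polynomial growth together form a polynomial ring.
 We extend Demailly's theorem on the curve $e^x+e^y=1$ to all subvarieties of a torus, prove a Picard theorem, and extend the Liouville theorem
 of Kuchment and Pinchover for periodic elliptic systems to nilpotent coverings.
\end{abstract}

\maketitle

\section{Introduction}

Liouville's theorem says that a bounded entire function is constant and, more generally, that an entire function of polynomial growth is a
polynomial.
Both statements have analogs on a manifold with a large discrete group of symmetries.
The second becomes the assertion that the functions of any given polynomial growth form a finite-dimensional space.

Bounded functions are well understood when the group is nilpotent.
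Lin~\cite{Lin} proved that they are constant on any nilpotent covering of a compact complex manifold, or of a Zariski open subset of one.
Lyons and Sullivan~\cite{LS} showed that this fails for solvable coverings.

Less is known about polynomial growth.
Over a compact K\"ahler manifold holomorphic functions are harmonic, and finite-dimensionality on nilpotent coverings follows from work of
Colding and Minicozzi~\cite{CM}.
Brudnyi~\cite{Br} described these functions on abelian coverings in the K\"ahler case.
Kuchment and Pinchover~\cite{KP} removed the K\"ahler hypothesis for abelian coverings, as part of a theorem on periodic elliptic equations that
generalizes results of Avellaneda and Lin~\cite{AL} and Moser and Struwe~\cite{MS}.
Their proof uses Floquet theory, and they left open the case of nilpotent coverings; see also the survey~\cite{Ku}.

Over a noncompact base, the model result is due to Demailly~\cite{De}.
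Answering a question of Rubel, he showed that a holomorphic function of polynomial growth on the curve $e^x+e^y=1$ is the restriction of a
polynomial.
This curve is an abelian covering of the thrice-punctured sphere.
Some such structure is needed, as a smooth connected analytic curve in $\CC^2$ may carry nonconstant bounded functions
(see~\cite{Fr} for an explicit construction).

We settle the nilpotent case, with no K\"ahler hypothesis and over any Zariski open subset of a compact complex manifold.
Theorem~\ref{T:ring} shows that the holomorphic functions of polynomial growth form a polynomial ring in finitely many variables, and that the
order of growth is a weighted degree.
As a consequence, Demailly's theorem holds for every subvariety of a torus, in any dimension and codimension.
We also show that a nonconstant function of polynomial growth omits at most countably many values, and none if the base is compact.

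These results rest on a general principle.
For linear equations invariant under a nilpotent group, if the bounded solutions form a finite-dimensional space, then so do the solutions of any
given polynomial growth.
This extends the theorem of Kuchment and Pinchover on elliptic systems to nilpotent coverings.
The proof treats one central element at a time, as did Margulis~\cite{Ma} and Lin~\cite{Lin}.
In place of Floquet theory, we locate the spectrum of a central element by a compactness argument with slowly varying weights, and then apply the
theorem of Gelfand and Hille~\cite{Hi}.

Section~\ref{S:background} fixes notation and states the results we quote.
In Section~\ref{S:modules} we prove the general principle and apply it to elliptic systems.
Section~\ref{S:ring} describes the holomorphic functions of polynomial growth, and Section~\ref{S:values} studies the values they omit.

\section{Coverings and growth}\label{S:background}

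Let $\Lambda$ be a finitely generated nilpotent group with identity $e$, and write $|\gamma|$ for word length with respect to a finite symmetric
generating set.
A \demph{character} is a homomorphism $\chi\colon\Lambda\to\CC^\times$.
Let $I_\chi$ be the kernel of the induced map $\CC[\Lambda]\to\CC$, which is spanned by the elements $\chi(g)^{-1}g-1$.
For the trivial character this is the augmentation ideal $I$.

Let $r_j$ be the rank of the $j$th quotient of the lower central series of $\Lambda$.
These ranks do not change on passing to a subgroup of finite index, and their sum $h$ is the \demph{Hirsch length}.
For real $N\geq0$, let $m_N$ be the number of monomials of weight at most $N$ in $h$ variables, of which $r_j$ have weight $j$.
Quillen~\cite{Qu} identified $\bigoplus_k I^k/I^{k+1}$ with the enveloping algebra of the graded complex Lie algebra of the lower central series.
The automorphism $g\mapsto\chi(g)^{-1}g$ of $\CC[\Lambda]$ takes $I$ to $I_\chi$, so for every character $\chi$,
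\begin{equation}\label{Eq:count}
  \dim \CC[\Lambda]/I_\chi^{\lfloor N\rfloor+1}\ =\ m_N\ \leq\ (1+N)^h\,.
\end{equation}

Let $\overline{X}$ be a compact connected complex manifold, let $D\subset\overline{X}$ be a possibly empty normal crossing divisor, and set
$X:=\overline{X}\smallsetminus D$.
By resolution of singularities, every connected manifold that is Zariski open in a compact complex space has this form.
Cover $\overline{X}$ by finitely many unit polydiscs, which we call \demph{charts}.
We require that the coordinates of a chart extend to a neighborhood of the closed polydisc of radius $2$, in which $D$ is given by
$z_1\dotsb z_k=0$.
Here $k\geq0$ depends on the chart.

Give $X$ the metric induced by a Hermitian metric on the logarithmic tangent bundle $T_{\overline{X}}(-\log D)$.
On each polydisc of radius $2$ this is comparable to
\[
   \sum_{j\leq k}\frac{|dz_j|^2}{|z_j|^2}\ +\ \sum_{j>k}|dz_j|^2\,.
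\]
Any two such metrics are comparable.
When $D$ is empty, this is an arbitrary Hermitian metric on a compact manifold.

Let $\pi\colon Y\to X$ be a connected Galois covering whose deck group is \demph{virtually nilpotent}, that is, it has a nilpotent subgroup
$\Lambda$ of finite index.
This acts on functions by $(gf)(y):=f(g^{-1}y)$.
Fix $y_0\in Y$ and let $d(y)$ be the distance from $y_0$ to $y$ in the lifted metric.
Write $\calO_N$ for the space of holomorphic functions $f$ on $Y$ such that $|f|/(1+d)^N$ is bounded.
The union $\calA:=\bigcup_N\calO_N$ is the ring of functions of \demph{polynomial growth}.

In each chart, consider the set where $|z_j|=1$ for $j\leq k$ and $|z_j|\leq1$ for $j>k$.
The union $K_0$ of these sets is a compact subset of $X$.
Choose a compact set $K\subset Y$ with $y_0$ in its interior such that $\Lambda K\supset\pi^{-1}(K_0)$.
We call $\Lambda K$ the \demph{core} of $Y$.
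When $D$ is empty, the core is all of $Y$.

We need two estimates for $d$.
Throughout, $C$ is a positive constant that may change from one occurrence to the next.
Polar coordinates along $D$ exhibit $X$ as the interior of a compact manifold with corners, over which the covering extends.
Our metric dominates a multiple of any Riemannian metric on that compact manifold.
By the \v{S}varc--Milnor lemma, $\Lambda$ is finitely generated and $|\gamma|\leq C(1+d(\gamma y_0))$.
With the triangle inequality, this gives
\begin{equation}\label{Eq:word}
   C^{-1}(1+|\gamma|)\ \leq\ 1+d(\gamma y)\ \leq\ C(1+|\gamma|)\qquad\mbox{for }\gamma\in\Lambda,\ y\in K\,.
\end{equation}
Next, if $s$ is the canonical section of $\calO(D)$ and $\|\cdot\|$ is a smooth Hermitian norm, then $\log\|s\|$ has bounded differential on $X$.
Thus if $\pi(y)$ lies in a chart and has coordinates $z$,
\begin{equation}\label{Eq:depth}
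   0\ <\ -\log|z_j|\ \leq\ C(1+d(y))\qquad\mbox{for }j\leq k\,.
\end{equation}

Our starting point is the theorem of Lin.

\begin{proposition}[\cite{Lin}]\label{P:Lin}
 Suppose that every bounded continuous plurisubharmonic function on a connected complex manifold is constant.
 Then every bounded holomorphic function on a connected Galois covering of it with nilpotent deck group is constant.
\end{proposition}

The hypothesis holds for $X$, as a bounded plurisubharmonic function extends to $\overline{X}$.
It also holds for the finite covering $Y/\Lambda$.
Indeed, the maximum of such a function over the fibers of $Y/\Lambda\to X$ is plurisubharmonic on $X$ and hence constant, so the function attains
its supremum.
Therefore $\calO_0=\CC$.

We will also use the Gelfand--Hille theorem.

\begin{proposition}[\cite{Hi}]\label{P:GH}
 Let $U$ be a bounded operator on a complex Banach space with spectrum $\{1\}$, and let $m$ be a positive integer.
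 If $\|U^n\|=o(|n|^m)$ as $n\to\pm\infty$, then $(U-1)^m=0$.
\end{proposition}

\section{From bounded solutions to polynomial growth}\label{S:modules}

In this section $\Lambda$ is any finitely generated nilpotent group and $E$ is a complex Banach space.
The group acts on maps $f\colon\Lambda\to E$ by $(gf)(\gamma):=f(g^{-1}\gamma)$.
Given an invariant linear space $\calF$ of such maps and $N\geq0$, let $\calF_N$ be the subspace on which
\[
   \|f\|_N\ :=\ \sup_{\gamma\in\Lambda}\ \frac{\|f(\gamma)\|}{(1+|\gamma|)^N}
\]
is finite.
It is invariant, since
\begin{equation}\label{Eq:norm}
   \|gf\|_N\ \leq\ (1+|g|)^N\,\|f\|_N\,.
\end{equation}

\begin{definition}
 The space $\calF$ is a \demph{Montel module} if, for every $N$, each bounded sequence in $\calF_N$ has a subsequence that converges pointwise to
 an element of $\calF$.
 \hfill$\diamond$
\end{definition}

In a Montel module each $\calF_N$ is a Banach space, because it is closed in the space of all maps of finite norm.
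By~\eqref{Eq:norm}, $\Lambda$ acts on $\calF_0$ by isometries, so any character occurring in $\calF_0$ is unitary.
Conversely, an eigenvector $f\in\calF$ with a unitary character has $\|f(\gamma)\|$ constant, and so lies in $\calF_0$.

\begin{theorem}\label{T:module}
 Let $\calF$ be a Montel module such that $\calF_0$ is finite-dimensional and spanned by eigenvectors of $\Lambda$.
 Let $S$ be the set of their characters.
 Then for every $N\geq0$,
 \[
    \calF_N\ =\ \bigoplus_{\chi\in S}\ \bigl\{f\in\calF \mid I_\chi^{\lfloor N\rfloor+1}f=0\bigr\}
    \qquad\mbox{and}\qquad
    \dim\calF_N\ \leq\ m_N\dim\calF_0\,.
 \]
\end{theorem}

The analytic part of the proof is the following lemma.

\begin{lemma}\label{L:central}
 Let $\calF$ be a Montel module and suppose that the action of $z\in\Lambda$ on $\calF$ commutes with that of $\Lambda$.
 If $q$ is a nonzero polynomial with $q(z)\calF_0=0$, then $q(z)^{\lfloor N\rfloor+1}\calF_N=0$ for every $N\geq0$.
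\end{lemma}

\begin{proof}
 Set $T:=q(z)$, a bounded operator on $\calF_N$.
 For each $R\geq1$, the formula
 \[
    \|f\|_{N,R}\ :=\ \sup_{\gamma\in\Lambda}\ \frac{\|f(\gamma)\|}{(R+|\gamma|)^N}
 \]
 defines an equivalent norm on $\calF_N$.
 We claim that the corresponding operator norm of $T$ tends to zero as $R\to\infty$.

 Otherwise there are $\epsilon>0$, numbers $R_j\to\infty$, maps $f_j\in\calF_N$ with $\|f_j\|_{N,R_j}\leq1$, and elements $\gamma_j\in\Lambda$ such
 that
 \[
    \|(Tf_j)(\gamma_j)\|\ \geq\ \epsilon A_j^N\,,\qquad\mbox{where}\quad A_j\ :=\ R_j+|\gamma_j|\,.
 \]
 Set $b_j:=A_j^{-N}\gamma_j^{-1}f_j\in\calF$, so that $b_j(\gamma)=A_j^{-N}f_j(\gamma_j\gamma)$.
 Then
 \[
    \|b_j(\gamma)\|\ \leq\ \Bigl(1+\frac{|\gamma|}{A_j}\Bigr)^N
    \qquad\mbox{and}\qquad
    \|(Tb_j)(e)\|\ \geq\ \epsilon\,,
 \]
 where the second inequality uses that $T$ commutes with $\gamma_j^{-1}$.
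 By the first inequality the $b_j$ are bounded in $\calF_N$, so a subsequence converges pointwise to some $b\in\calF$.
 As $A_j\to\infty$, we have $b\in\calF_0$.
 The value $(Tb_j)(e)$ is a fixed finite linear combination of values of $b_j$.
 Hence $\|(Tb)(e)\|\geq\epsilon$, which contradicts $T\calF_0=0$ and proves the claim.

 The spectral radius of $T$ on $\calF_N$ is at most each of these operator norms, so it is zero.
 Thus the spectrum of $z$ on $\calF_N$ consists of roots of $q$.
 The Riesz projections decompose $\calF_N$ into finitely many closed $z$-invariant subspaces, on each of which the spectrum of $z$ is a single root
 $\lambda$.
 By~\eqref{Eq:norm}, $\|z^n\|=O(|n|^N)$ as $n\to\pm\infty$, and so $|\lambda|=1$.
 Applying Proposition~\ref{P:GH} to $\lambda^{-1}z$ shows that $(z-\lambda)^{\lfloor N\rfloor+1}$ vanishes on that subspace.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:module}]
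 If $\calF_0=0$, then Lemma~\ref{L:central} with $z=e$ and $q=1$ gives $\calF_N=0$.
 We assume that $S\neq\emptyset$.
 Refining a central series gives normal subgroups
 \[
    \{e\}\ =\ G_0\ \subset\ G_1\ \subset\ \dotsb\ \subset\ G_l\ =\ \Lambda\,,
 \]
 where $G_{i+1}$ is generated by $G_i$ and an element $z_i$ that is central modulo $G_i$.
 For $\chi\in S$, set
 \[
    \calF(\chi,i)\ :=\ \{f\in\calF \mid gf=\chi(g)f\ \mbox{ for all }g\in G_i\}\,.
 \]
 This is $\Lambda$-invariant because $G_i$ is normal, and it is closed in $\calF$ under pointwise limits.
 Thus it is a Montel module.
 The commutator of $z_i$ with any element of $\Lambda$ lies in $G_i\cap\ker\chi$, so $z_i$ commutes with $\Lambda$ on $\calF(\chi,i)$.

 We show by descending induction on $i$ that, for all $\chi\in S$, the module $\calF(\chi,i)_N$ is finite-dimensional and its composition factors are
 characters in $S$.
 For $i=l$ it is an eigenspace in $\calF_0$.
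 Let $i<l$, and let $S'\subset S$ consist of the characters that agree with $\chi$ on $G_i$.
 Then $\calF(\chi,i)_0$ is the sum of the eigenspaces of the characters in $S'$, and it is annihilated by $\prod_{\psi\in S'}(z_i-\psi(z_i))$.
 By Lemma~\ref{L:central}, $\calF(\chi,i)_N$ is annihilated by a product $T_1\dotsb T_s$ of commuting $\Lambda$-equivariant operators, each of the form
 $z_i-\psi(z_i)$ with $\psi\in S'$.
 The kernel of such an operator on $\calF(\chi,i)_N$ is $\calF(\psi,i{+}1)_N$.
 The submodules $\ker(T_1\dotsb T_a)$ filter $\calF(\chi,i)_N$, and $T_1\dotsb T_{a-1}$ embeds the $a$th quotient in $\ker T_a$.
 This completes the induction.
 Taking $i=0$ gives the assertion for $\calF_N$.

 Every extension of one character of $\Lambda$ by a different character splits.
 To see this, write the extension with triangular $2\times2$ matrices and choose $g\in\Lambda$ having distinct eigenvalues.
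 Taking the commutator with $g$ multiplies the corner entry of a unipotent triangular matrix by a nonzero constant.
 As $\Lambda$ is nilpotent, its image contains no nontrivial unipotent matrix.
 The image is therefore abelian, and it preserves both eigenlines of $g$.
 It follows that $\calF_N$ is a direct sum of submodules $M_\chi$ for $\chi\in S$, where $M_\chi$ is annihilated by a power of $I_\chi$.

 Fix $\chi\in S$ and write $\overline{g}:=\chi(g)^{-1}g$.
 Let $f\in M_\chi$ be nonzero and let $k$ be maximal with $I_\chi^kf\neq0$.
 Choose $g_1,\dotsc,g_k\in\Lambda$ such that $b:=(\overline{g}_1-1)\dotsb(\overline{g}_k-1)f$ is nonzero.
 Then $b$ is an eigenvector, so $b(e)\neq0$.
 Since $\overline{g}^{\,n}-1\equiv n(\overline{g}-1)$ modulo $I_\chi^2$,
 \[
    (\overline{g}_1^{\,n}-1)\dotsb(\overline{g}_k^{\,n}-1)f\ =\ n^k\,b\,.
 \]
 The value at $e$ of the left side is a sum of $2^k$ unimodular multiples of values of $f$ at elements of length $O(n)$.
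 It is $O(n^N)$, and so $k\leq N$.
 Thus $I_\chi^{\lfloor N\rfloor+1}M_\chi=0$.

 Conversely, any $f\in\calF$ with $I_\chi^{k+1}f=0$ lies in $\calF_k$.
 This holds for $k=0$.
 For $k>0$ and each generator $g$, induction gives $(\overline{g}-1)f\in\calF_{k-1}$, so that
 \[
    \|f(g^{-1}\gamma)\|\ \leq\ \|f(\gamma)\|+C(1+|\gamma|)^{k-1}\,.
 \]
 Summing along a shortest word shows that $f\in\calF_k$.
 This proves the formula for $\calF_N$.

 Finally, let $M^k\subset M_\chi$ be the subspace annihilated by $I_\chi^{k+1}$, so that $M^0$ is the $\chi$-eigenspace of $\calF_0$.
 Sending $f$ to the map $a\mapsto af$ embeds $M^k/M^{k-1}$ in $\Hom(I_\chi^k/I_\chi^{k+1},M^0)$.
 By~\eqref{Eq:count}, $\dim M_\chi\leq m_N\dim M^0$, and we sum over $\chi\in S$.
\end{proof}

Our first application does not involve a complex structure.
For abelian coverings it is due to Kuchment and Pinchover~\cite{KP}.

\begin{theorem}\label{T:elliptic}
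 Let $P$ be a linear differential operator between complex vector bundles on a closed manifold, with smooth coefficients and injective principal
 symbol.
 On a connected Galois covering with virtually nilpotent deck group, let $V_N$ be the space of solutions of $Pf=0$ that are $O((1+d)^N)$, where
 $d$ is the distance to a base point.
 If $V_0$ is finite-dimensional, then $V_N=V_{\lfloor N\rfloor}$ and $\dim V_N\leq m_N\dim V_0$ for all $N\geq0$.
\end{theorem}

\begin{proof}
 The deck group preserves the supremum norm on $V_0$.
 The closure in $GL(V_0)$ of the image of a nilpotent subgroup of finite index is thus a compact nilpotent Lie group, and its identity component is a
 torus.
 Hence there is a nilpotent subgroup $\Lambda$ of finite index whose eigenvectors span $V_0$.

 Choose a compact set $K$ whose $\Lambda$-translates fill the covering, and let $E$ be the space of continuous sections over $K$.
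 Identify a solution $f$ with the map $\gamma\mapsto(\gamma^{-1}f)|_K$.
 This identification is equivariant, and by the \v{S}varc--Milnor lemma the resulting space $\calF$ has $\calF_N=V_N$.
 By interior elliptic estimates, a locally bounded sequence of solutions has a subsequence converging locally uniformly to a solution.
 So $\calF$ is a Montel module, and Theorem~\ref{T:module} applies.
\end{proof}

\begin{example}
 Let $P$ be the sum of a Laplace--Beltrami operator and a real vector field.
 Its bounded solutions on a nilpotent covering are constant~\cite{LP}, and so $\dim V_N\leq m_N$.
 The operator need not be symmetric, and its drift need not be centered.
 \hfill$\diamond$
\end{example}

\section{The ring of functions of polynomial growth}\label{S:ring}

We return to the covering $Y\to X=\overline{X}\smallsetminus D$ of Section~\ref{S:background}.

\begin{theorem}\label{T:ring}
 Let $Y\to X$ be a connected Galois covering whose deck group is virtually nilpotent, of Hirsch length $h$.
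 Then $\dim\calO_N\leq m_N$ for every $N\geq0$.
 Moreover, there are holomorphic functions $u_1,\dotsc,u_r$ on $Y$ with $0\leq r\leq h$, and positive integers $w_1,\dotsc,w_r$, such that for every
 $N\geq0$ the monomials
 \[
    u_1^{\alpha_1}\dotsb u_r^{\alpha_r}\qquad\mbox{with}\qquad w_1\alpha_1+\dotsb+w_r\alpha_r\ \leq\ N
 \]
 form a basis of $\calO_N$.
 In particular, $\calA=\CC[u_1,\dotsc,u_r]$ is a polynomial ring.
\end{theorem}

The map $(u_1,\dotsc,u_r)\colon Y\to\CC^r$ is analogous to the higher Albanese maps that Hain and Zucker~\cite{HZ} construct for algebraic
varieties using Hodge theory.

When $D$ is not empty, $\Lambda$ does not act cocompactly on $Y$.
The next lemma deals with this by showing that growth may be measured on the core.

\begin{lemma}\label{L:core}
 For each $N\geq0$ there is a constant $C_N$ with the following property.
 If $f\in\calA$ satisfies $|f|\leq(1+d)^N$ on the core, then $|f|\leq C_N(1+d)^N$ on $Y$.
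\end{lemma}

\begin{proof}
 Let $y\in Y$ and set $A:=1+d(y)$.
 Choose a chart containing $\pi(y)$.
 If $k=0$, then $y$ lies in the core, so assume that $k>0$.
 Write $z''$ for the coordinates $z_j$ with $j>k$, and let
 \[
    \Omega\ :=\ \bigl\{(\zeta,z'') \mid \re\zeta_j>-\tfrac12\ \mbox{ for }j\leq k\,,\ \ |z_j|<2\ \mbox{ for }j>k\bigr\}\,.
 \]
 The substitution $z_j=e^{-\zeta_j}$ for $j\leq k$ maps $\Omega$ to $X$.
 Choose a preimage of $\pi(y)$, and write its $\zeta$-coordinates as $t+i\eta$ with $t$ and $\eta$ real.
 As $\Omega$ is convex, there is a lift $\varphi\colon\Omega\to Y$ taking this preimage to $y$.
 It is Lipschitz, with a constant that does not depend on $y$.
 By~\eqref{Eq:depth}, $0<t_j\leq CA$.

 Fix $z''$ at its value at $\pi(y)$, and define
 \[
    p(\zeta)\ :=\ \prod_{j=1}^k\Bigl(1+\frac{\zeta_j-i\eta_j}{A}\Bigr)\,.
 \]
 We have $|1+w|\geq\max\{1,|w|\}$ when $\re w\geq0$.
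 Thus if every $\re\zeta_j\geq0$, then
 \begin{equation}\label{Eq:cusp}
    1+d(\varphi(\zeta,z''))\ \leq\ A+C|\zeta-t-i\eta|\ \leq\ CA\,|p(\zeta)|\,.
 \end{equation}
 Let $F(\zeta):=f(\varphi(\zeta,z''))/p(\zeta)^N$, using the principal branch for the power of each factor.
 This is holomorphic near the product of the closed right half-planes, and it has polynomial growth on that product as $f\in\calA$.

 When every $\zeta_j$ is imaginary, $\varphi(\zeta,z'')$ lies over $K_0$ and hence in the core.
 There $|F|\leq(CA)^N$ by~\eqref{Eq:cusp}.
 The Phragm\'en--Lindel\"of principle, applied to $\zeta_1,\dotsc,\zeta_k$ in turn, extends this bound to the whole product.
 As $|p(t+i\eta)|\leq C$, we obtain $|f(y)|\leq C_NA^N$, with $C_N$ independent of $f$ and $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ring}]
 Let $E$ be the space of continuous functions on $K$.
 Sending $f\in\calA$ to the map $\gamma\mapsto(\gamma^{-1}f)|_K$ is equivariant, and it is injective because $K$ has interior and $Y$ is connected.
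 Let $\calF$ be its image.
 By~\eqref{Eq:word} and Lemma~\ref{L:core}, $\calF_N$ corresponds to $\calO_N$, and $\|f\|_N$ is equivalent to the supremum on $Y$ of $|f|/(1+d)^N$.
 Montel's theorem then shows that $\calF$ is a Montel module.
 Since $\calO_0=\CC$, Theorem~\ref{T:module} gives $\dim\calO_N\leq m_N$ and
 \begin{equation}\label{Eq:differences}
    \calO_N\ =\ \bigl\{f\in\calA \mid I^{\lfloor N\rfloor+1}f=0\bigr\}\,.
 \end{equation}
 In particular $\calO_N=\calO_{\lfloor N\rfloor}$.

 Set $\calO_{-1}:=0$ and consider the graded algebra $B:=\bigoplus_{n\geq0}\calO_n/\calO_{n-1}$.
 Its graded pieces are finite-dimensional, and $B_0=\CC$.
 For $g\in\Lambda$, the operator $g-1$ maps $\calO_n$ to $\calO_{n-1}$ by~\eqref{Eq:differences}.
 The identity
 \[
    (g-1)(ff')\ =\ (g-1)f\cdot f'\ +\ f\cdot(g-1)f'\ +\ (g-1)f\cdot(g-1)f'
 \]
 shows that it induces a derivation $\partial_g$ of $B$ of degree $-1$.
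 No nonzero homogeneous element of positive degree is annihilated by all the $\partial_g$.
 Indeed, if $f\in\calO_n$ with $n>0$ and $If\subset\calO_{n-2}$, then $I^nf=0$, and so $f\in\calO_{n-1}$.

 Fix $m\geq0$ and let $B'\subset B$ be the subalgebra generated by the elements of degree at most $m$.
 It is finitely generated and stable under each $\partial_g$.
 We show that it is smooth, by an argument with differential ideals that goes back to Seidenberg~\cite{Se}.
 Let $J\subset B'$ be a nonzero ideal preserved by every $\CC$-algebra automorphism.
 The grading defines an action of $\CC^\times$, so $J$ is homogeneous.
 Each $\partial_g$ is locally nilpotent, so $J$ is preserved by $\exp(t\partial_g)$ for all $t\in\CC$, and therefore by $\partial_g$.
 A nonzero homogeneous element of least degree in $J$ is then annihilated by all the $\partial_g$.
 It is a constant, and $J=B'$.

 Applied to the nilradical, this shows that $B'$ is reduced.
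 The ideal of the singular locus of $\Spec B'$ is then nonzero, so it is the unit ideal and $\Spec B'$ is smooth.
 Smoothness at the homogeneous maximal ideal implies that a minimal set of homogeneous generators of $B'$ has $\dim B'$ elements.
 These generators are therefore algebraically independent.
 There are at most $h$ of them, since $\dim\calO_N\leq(1+N)^h$ for all $N$.

 Now choose a minimal set of homogeneous generators of $B$.
 Those of degree at most $m$ minimally generate $B'$.
 As $m$ was arbitrary, this set has $r\leq h$ elements, and they are algebraically independent.
 Let $w_1,\dotsc,w_r$ be their degrees and let $u_i\in\calO_{w_i}$ be representatives.
 The monomials of weight $n$ in the $u_i$ give a basis of $\calO_n/\calO_{n-1}$, and the theorem follows by induction on $n$.
\end{proof}

To identify $\calA$ in examples, it is enough to look at one orbit.

\begin{lemma}\label{L:orbit}
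 If $f\in\calA$ vanishes on $\Lambda y_0$, then $f=0$.
\end{lemma}

\begin{proof}
 Suppose that $f\neq0$, and let $n$ be maximal with $I^nf\neq0$.
 By~\eqref{Eq:differences}, $I^nf$ consists of constants.
 But every element of $\CC[\Lambda]f$ vanishes at $y_0$.
\end{proof}

Demailly's theorem~\cite{De} is the case of the next result in which $Z$ is the line $z_1+z_2=1$.

\begin{theorem}\label{T:torus}
 Let $Z\subset(\CC^\times)^n$ be an irreducible subvariety with smooth locus $X$, and let $Y\subset\CC^n$ be a connected component of
 $\exp^{-1}(X)$.
 Every holomorphic function $f$ on $Y$ with $|f(x)|\leq C(1+|x|)^N$ is the restriction of a polynomial of degree at most $N$.
\end{theorem}

\begin{proof}
 The map $\exp\colon Y\to X$ is a Galois covering whose deck group $\Lambda$ is a subgroup of $(2\pi i\ZZ)^n$.
 Choose a smooth projective compactification of $X$ with normal crossing boundary.
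 The forms $dx_j=dz_j/z_j$ have logarithmic poles, so they are bounded in our metric.
 Thus $|x|\leq C(1+d)$ on $Y$, and $\calO_N$ contains $f$ and all polynomials of degree at most $N$.

 By~\eqref{Eq:differences}, all differences of order $\lfloor N\rfloor+1$ of the function $\gamma\mapsto f(y_0+\gamma)$ on $\Lambda$ vanish.
 It is therefore a polynomial of degree at most $N$ in the coordinates given by a basis of $\Lambda$.
 Such a basis is linearly independent over $\CC$, so there is a polynomial $P$ on $\CC^n$ of degree at most $N$ that agrees with $f$ on
 $y_0+\Lambda$.
 By Lemma~\ref{L:orbit}, $f=P$ on $Y$.
\end{proof}

\begin{example}\label{Ex:polylog}
 The bounds in Theorem~\ref{T:ring} are attained in every nilpotency class.
 Let $X=\PP^1\smallsetminus\{0,1,\infty\}$, and let $Y$ be the covering whose group $\Lambda$ is the largest quotient of $\pi_1(X)$ that is nilpotent of
 class $c$.
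 The iterated integrals of $dz/z$ and $dz/(1{-}z)$ of length $n\leq c$ are single-valued on $Y$.
 They lie in $\calO_n$, as both forms are bounded.
 By Chen's theorem~\cite{Chen}, their restrictions to $\Lambda y_0$ span the functions on $\Lambda$ annihilated by $I^{c+1}$.
 These include a system of Mal'cev coordinates, and so they generate the algebra of all functions on $\Lambda$ annihilated by a power of $I$.

 By Lemma~\ref{L:orbit}, restriction is an isomorphism from $\calA$ onto that algebra.
 Thus $\dim\calO_N=m_N$ and $r=h$.
 The holomorphic functions of polynomial growth on $Y$ are exactly the polynomials in logarithms and multiple polylogarithms of weight at most $c$.
 \hfill$\diamond$
\end{example}

\section{Most values are attained}\label{S:values}

A nonconstant polynomial on $\CC$ takes every value.
On Demailly's curve $e^x+e^y=1$, the function $x$ omits each point of $2\pi i\ZZ$, and each of these is the limit of $x$ along a path on which
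$\re y\to-\infty$.
We show that omitted values always arise as such limits.

For each chart and each $j\leq k$, consider the path in $X$ given by $z_j=e^{-t}$ for $t\geq0$, with $z_l=1$ for the other indices $l\leq k$ and
$z_l=0$ for $l>k$.
A \demph{ray} is a lift to $Y$ of one of these finitely many paths.
There are at most countably many rays, and there are none when $D$ is empty.

\begin{theorem}\label{T:Picard}
 If a nonconstant function $f\in\calA$ omits a value $c\in\CC$, then $f$ tends to $c$ along some ray.
 Consequently $f$ omits at most countably many values, and $f$ is surjective when $X$ is compact.
\end{theorem}

For instance, a nonconstant polynomial in the functions of Example~\ref{Ex:polylog} takes all but countably many values on some branch.
The proof begins with a lower bound on the core.

\begin{lemma}\label{L:lower}
 If $f\in\calA$ has no zeros, then there is an $L\geq0$ such that $1/|f|\leq C(1+d)^L$ on the core.
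\end{lemma}

\begin{proof}
 Let $n$ be the least nonnegative integer with $f\in\calO_n$.
 By~\eqref{Eq:differences}, there is an element $a=\sum_g a_g\,g$ of $I^n$ with $af=1$.
 For $\gamma\in\Lambda$, set $f_\gamma:=\gamma^{-1}f$.
 As $a(\gamma^{-1}-1)\in I^{n+1}$, we also have $af_\gamma=1$.
 Evaluating at $y_0$ shows that $|f_\gamma|\geq\delta$ at some point of the finite set $\Phi:=\{g^{-1}y_0 \mid a_g\neq0\}$, where
 $\delta:=1/\sum_g|a_g|$.

 Let $U\subset Y$ be a connected, relatively compact open set containing $K\cup\Phi$.
 On $U$ we have $|f_\gamma|\leq M_\gamma:=C(1+|\gamma|)^n$, with $C\geq1$ independent of $\gamma$.
 Since $f$ has no zeros, $\log(M_\gamma/|f_\gamma|)$ is a nonnegative pluriharmonic function on $U$.
 It is at most $\log(M_\gamma/\delta)$ at a point of $\Phi$.
 By Harnack's inequality it is at most $C\log(M_\gamma/\delta)$ on $K$.
 Thus $1/|f|$ is bounded on $\gamma K$ by a fixed polynomial in $|\gamma|$, and we conclude by~\eqref{Eq:word}.
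\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Picard}]
 We may assume that $c=0$.
 Suppose that $f\in\calO_N$ has no zeros and does not tend to $0$ along any ray.
 We will show that $1/f\in\calA$.
 As the units of the polynomial ring $\calA$ are constant, this proves the theorem.

 Let $L$ be as in Lemma~\ref{L:lower}, and let $y\in Y$ lie outside the core.
 Take $A$, $\Omega$, $\varphi$, and $p$ as in the proof of Lemma~\ref{L:core}, and set
 \[
    v\ :=\ -\log|f\circ\varphi|\ -\ L\log|p|\,.
 \]
 With $z''$ fixed at its value at $\pi(y)$, Lemma~\ref{L:lower} and~\eqref{Eq:cusp} give $v\leq\log(CA^L)$ whenever every $\zeta_j$ is imaginary.
 We claim that, as a function of any one $\zeta_j$ in the right half-plane, $v$ is the Poisson integral of its values on the imaginary axis.
 Given this, the bound on $v$ extends to the product of half-planes one variable at a time.
 Evaluating at $\zeta=t+i\eta$ gives $1/|f(y)|\leq CA^L$ with $C$ independent of $y$, as required.

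 To prove the claim, note that $|1+w|\geq\max\{\frac12,|w|\}$ when $\re w>-\frac12$.
 As $\varphi$ is Lipschitz and $f\in\calO_N$, there is a constant $C_\varphi$ such that
 \[
    H\ :=\ C_\varphi\ +\ N\sum_{l=1}^k\log|1+\zeta_l|\ -\ \log|f\circ\varphi|
 \]
 is a positive pluriharmonic function on $\Omega$.
 Fix all variables except $\zeta_j$.
 Then $H$ is positive and harmonic near the closed right half-plane.
 By the Herglotz representation, it is the sum of the Poisson integral of its boundary values and $\tau\re\zeta_j$, where $\tau\geq0$ is the limit of
 $H/\zeta_j$ as $\zeta_j\to+\infty$ along the real axis.

 Harnack's inequality in the other variables compares the values of $H$ at any two choices of them, with a constant independent of $\zeta_j$.
 So if $\tau>0$ for one choice, then $\tau>0$ when the other variables are all zero.
 In that case $f$ decays exponentially along a ray, contrary to our assumption.
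 Hence $\tau=0$.

 Finally, as a function of $\zeta_j$, the difference $v-H$ is a constant plus a linear combination of $\log|1+\zeta_j|$ and
 $\log|1+(\zeta_j-i\eta_j)/A|$.
 Each of these is the Poisson integral of its boundary values, which proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL}
M.~Avellaneda and F.-H.~Lin, \emph{Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{309} (1989), 245--250.

\bibitem{Br}
A.~Brudnyi, \emph{Holomorphic functions of polynomial growth on abelian coverings of a compact complex manifold},
Comm. Anal. Geom. \textbf{6} (1998), 485--510.

\bibitem{Chen}
K.-T.~Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. \textbf{83} (1977), 831--879.

\bibitem{CM}
T.~H.~Colding and W.~P.~Minicozzi~II, \emph{Harmonic functions on manifolds}, Ann. of Math. (2) \textbf{146} (1997), 725--747.

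\bibitem{De}
J.-P.~Demailly, \emph{Fonctions holomorphes \`a croissance polynomiale sur la surface d'\'equation $e^x+e^y=1$},
Bull. Sci. Math. (2) \textbf{103} (1979), 179--191.

\bibitem{Fr}
M.~Frank, \emph{A Fatou--Bieberbach definition of the reals that does not come from exponential quotients}, 2026, arXiv:2612.11794.

\bibitem{HZ}
R.~M.~Hain and S.~Zucker, \emph{Unipotent variations of mixed Hodge structure}, Invent. Math. \textbf{88} (1987), 83--124.

\bibitem{Hi}
E.~Hille, \emph{On the theory of characters of groups and semi-groups in normed vector rings},
Proc. Nat. Acad. Sci. U.S.A. \textbf{30} (1944), 58--60.

\bibitem{Ku}
P.~Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. (N.S.) \textbf{53} (2016), 343--414.

\bibitem{KP}
P.~Kuchment and Y.~Pinchover, \emph{Liouville theorems and spectral edge behavior on abelian coverings of compact manifolds},
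Trans. Amer. Math. Soc. \textbf{359} (2007), 5777--5815.

\bibitem{Lin}
V.~Ya.~Lin, \emph{Liouville coverings of complex spaces, and amenable groups}, Math. USSR-Sb. \textbf{60} (1988), 197--216.

\bibitem{LP}
V.~Ya.~Lin and Y.~Pinchover, \emph{Manifolds with group actions and elliptic operators}, Mem. Amer. Math. Soc. \textbf{112} (1994), no.~540.

\bibitem{LS}
T.~Lyons and D.~Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. \textbf{19} (1984), 299--323.

\bibitem{Ma}
G.~A.~Margulis, \emph{Positive harmonic functions on nilpotent groups}, Soviet Math. Dokl. \textbf{7} (1966), 241--244.

\bibitem{MS}
J.~Moser and M.~Struwe, \emph{On a Liouville-type theorem for linear and nonlinear elliptic differential equations on a torus},
Bol. Soc. Brasil. Mat. (N.S.) \textbf{23} (1992), 1--20.

\bibitem{Qu}
D.~G.~Quillen, \emph{On the associated graded ring of a group ring}, J. Algebra \textbf{10} (1968), 411--418.

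\bibitem{Se}
A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.

\end{thebibliography}

\end{document}
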